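\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\wh{\widehat}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Pointwise polynomial averages]{Pointwise polynomial averages for systems with two commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ and $T$ be commuting invertible measure preserving transformations of a probability space, and let $P$ be a polynomial with integer coefficients. We prove that
\[\frac1N\sum_{n=1}^N f_1(S^{P(n)}x)f_2(T^{P(n)}x)\]
has a limit almost everywhere whenever $f_1$ and $f_2$ are bounded. No assumption is made on the system. This answers a question of Bergelson for two commuting transformations and proportional polynomials, for instance along the squares.
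\end{abstract}
\maketitle

\section{Introduction}

Take commuting invertible measure preserving transformations $T_1,\dots,T_d$ of a probability space $(X,\mathcal X,\mu)$, integer polynomials $P_1,\dots,P_d$ and bounded functions $f_1,\dots,f_d$. A central problem of ergodic theory is the behavior, as $N\to\infty$, of
\begin{equation}\label{general}
\frac1N\sum_{n=1}^N f_1(T_1^{P_1(n)}x)\cdots f_d(T_d^{P_d(n)}x).
\end{equation}
Convergence in $L^2$ is settled. It was obtained for arithmetic progressions by Host and Kra \cite{HK}, for linear iterates by Tao \cite{Tao}, and in general by Walsh \cite{Walsh}.

Bergelson \cite[Question 9]{Be} asked whether \eqref{general} also converges almost everywhere. This is the commutative case of the Furstenberg--Bergelson--Leibman conjecture \cite{BL2}. Bourgain proved it for $d=1$ \cite{Bo1} and for two linear iterates of one transformation \cite{Bo2}. Linear iterates in distal systems were treated by Huang, Shao and Ye \cite{HSY} for one transformation, and by Donoso and Sun \cite{DS1,DS2} for commuting ones. Recent preprints of OpenAI treat arithmetic progressions for a mixing transformation \cite{O2}, and bound the variation of the triangular Hilbert transform \cite{O1}, the singular integral attached to two commuting transformations with linear iterates.

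For nonlinear iterates in arbitrary systems, the main results are those of Krause, Mirek and Tao \cite{KMT} and of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. The latter answers Bergelson's question for polynomials of \emph{distinct degrees}, where the averages depend only on the rational frequencies of the functions. This is no longer so when $P_1=P_2$, since every function invariant under $T_1^{-1}T_2$ then contributes. Our main result deals with that situation.

\begin{thm}\label{THM:1}
Let $S$ and $T$ be commuting invertible measure preserving transformations of a probability space $(X,\mathcal X,\mu)$ and let $P\in\Z[n]$. If $f_1\in L^{p_1}(\mu)$ and $f_2\in L^{p_2}(\mu)$ with $1/p_1+1/p_2<1$, then
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^N f_1(S^{P(n)}x)f_2(T^{P(n)}x)\]
exists for $\mu$-a.e. $x\in X$.
\end{thm}

It has the following consequence for recurrence.

\begin{cor}\label{COR}
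If $P(0)=0$ and $E\in\mathcal X$, then for $\mu$-a.e. $x\in E$ the set of $n\geq1$ with $S^{P(n)}x\in E$ and $T^{P(n)}x\in E$ has a natural density, and this density is positive.
\end{cor}

To our knowledge, Theorem \ref{THM:1} was open for every $P$ of degree at least two. Applied to powers of $S$ and $T$, it covers all pairs of proportional polynomials. Up to constant terms, what remains of Bergelson's question for $d=2$ is the case of non-proportional polynomials of equal degree. We do not treat that case, nor $d\geq3$.

In place of the topological model of \cite{DS1} we use a \emph{periodic model}: an average along all integers, weighted by the distribution of $P$ modulo a number $W$ that grows with the scale. In Section \ref{Sec:Model} we show that the model converges. The tool is the matrix energy method of \cite{O1}, which we adapt to averages in Section \ref{Sec:Linear}; for linear $P$ this adaptation is all that is needed. The adapted inequality improves when its test function is sparse, and complete bipartite graphs inside the values of $P$ let us use that gain as $W$ grows.

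In Section \ref{Sec:Pointwise} we compare the averages with the model. At scale $2^K$ the modulus can contain only the primes up to about $K$. The error caused by the larger primes is then a small negative power of $K$, and cannot be summed over $K$ scales. We control it by a square function estimate with many rational frequencies. This combines the telescoping of \cite{Ko,DKST} with Bombieri's bound for exponential sums and the uniform convexity of Schatten classes. To reach that estimate we extend the inverse theorem of Kravitz, Kuca and Leng \cite{KKL} to unbounded functions, by iterating an $\ell^p$-improving inequality of the type in \cite{HKLMY}. Improving inequalities play a related role in \cite{KMT}, and the separation into small and large scales goes back to \cite{Bo1}.

\section{Background and notation}

\subsection{Systems, arrays and kernels}
We fix $P$ of degree $D\geq1$. Inverting $S$ and $T$ if necessary, we assume that its leading coefficient $\beta$ is positive. Until the end of the paper $f_1,f_2$ take values in $[-1,1]$. Constants $C,c>0$ may change from line to line, and may depend on $P$ and on the kernel $\varphi$ in use.

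We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance to $\Z$. The symbol $\E$ denotes an expectation, a finite average, or the mean of a periodic function. For periodic $u$ we put $\wh u(\theta)=\E_m u(m)e(-\theta m)$. For $\varphi\colon\R\to\R$ we put $\varphi_L(t)=L^{-1}\varphi(t/L)$.

For $\kappa\in\ell^1(\Z)$ define, on $X$,
\begin{equation}\label{AX}
A_\kappa=\sum_m\kappa(m)\,(f_1\circ S^m)(f_2\circ T^m).
\end{equation}
An \emph{array} is a function $\Z^2\to[-1,1]$ that is periodic in both variables. For arrays $F,G$ we use the same symbol for
\begin{equation}\label{AZ}
A_\kappa(x,y)=\sum_z\kappa(x+y+z)F(x,z)G(y,z).
\end{equation}
If $F(x,z)=f_2(S^{-x}T^{x+z}x_0)$ and $G(y,z)=f_1(S^{y+z}T^{-y}x_0)$, then \eqref{AZ} is the value of \eqref{AX} at $S^{-x}T^{-y}x_0$. Restrict these functions to $(-M,M]^2$, extend them periodically, keep only $|x|,|y|\leq M/4$, integrate in $x_0$ and let $M\to\infty$. This gives Calder\'on's transference principle: a bound for the mean of a nonnegative continuous function of finitely many $A_\kappa$, valid for all arrays, holds on $X$ up to a factor $16$.

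We also use the large sieve: if $\Sigma\subset\R/\Z$ is $\tau$-separated and $I$ is an interval with $|I|\geq1/(2\tau)$, then $\sum_{\theta\in\Sigma}|\E_{m\in I}a(m)e(\theta m)|^2\leq3\,\E_I|a|^2$.

\subsection{Facts about the values of $P$}
Let $\nu_q(m)$ be the number of $r$ modulo $q$ with $P(r)\equiv m$. It has mean $1$, and $\nu_{qq'}=\nu_q\nu_{q'}$ for coprime $q,q'$.

\begin{lem}\label{local}
For every prime $p$ and $a'\geq a\geq1$,
\begin{equation}\label{tail}
\E|\nu_{p^{a'}}-\nu_{p^a}|\leq Cp^{-ca}.
\end{equation}
Now let $p$ be large, $\nu=\nu_{p^a}$ and $b_p=\nu-1$. For $\theta\neq0$ with denominator a power of $p$, put $\gamma_p(\theta)=Cp^{-1/2}$ if this denominator is $p$, and $\gamma_p(\theta)=C/p$ otherwise.
\begin{enumerate}
\item We have $\nu=\nu'+\nu''$, where $\nu'$ is $p$-periodic, $0\leq\nu'\leq D$, $\nu''\geq0$ and $\E\nu''\leq D/p$. In particular $s_p(h)=\E_m\nu''(m)\nu''(m+h)\geq0$ has mean at most $C/p^2$.
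\item We have $|\wh\nu(\theta)|\leq\gamma_p(\theta)$ and, for every $h$,
\[|\E_m\nu(m)\nu(m+h)e(-\theta m)|\leq\gamma_p(\theta)+s_p(h).\]
\item We have $\E_mb_p(m)b_p(m+h)=X_p(h)+s_p(h)$, where $X_p$ is $p$-periodic, $|X_p|\leq C$ and $|\E X_p|+\E X_p^2\leq C/p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ be a $p$-adic integer. If $P'(r)$ has valuation $j<a/2$, Hensel's lemma shows that $P$ sends the uniform measure on the class of $r$ modulo $p^{a-j}$ to the uniform measure on a class modulo $p^a$. The remaining $r$ are close to a root of $P'$ and have measure at most $Cp^{-a/(2D)}$. This proves \eqref{tail}. It also proves (1), if $\nu'$ counts the $r$ with $p\nmid P'(r)$.

In (2), the terms with exactly one factor $\nu''$ are $O(1/p)$, and the terms involving only $\nu'$ vanish unless the denominator is $p$. In that case they are, up to $O(1/p)$, equal to $p^{-1}\sum e(-\theta P(r))$, summed over $\mathbb F_p$ or over the curve $P(r')-P(r)=h$. For large $p$, an exponential sum along a curve of bounded degree is $O(p^{1/2})$ if its phase is a polynomial of bounded degree that is nonconstant on every geometric component \cite[Theorem 6]{Bom}. This applies, since only finitely many points of the curve share a given value of $P(r)$.

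In (3), each term of $X_p$ other than the constant contains a factor $\nu'$, so $X_p$ is bounded and $p$-periodic. Its mean is $-\E s_p$, and its other Fourier coefficients are $|\wh\nu|^2-|\wh{\nu''}|^2=O(1/p)$.
\end{proof}

For a nonnegative $\varphi\in C_c^\infty((0,\infty))$ and large $L$, the \emph{polynomial kernel} is
\[\omega_L=\sum_{n\geq1}\varphi_L(P(n))P'(n)\,\delta_{P(n)}.\]
Its weights are nonnegative, are supported on $n\asymp L^{1/D}$, and have total variation $O(L^{-1/D})$. Partial summation and Weyl's inequality \cite[Proposition 4.3]{GT} show that, for every interval $I$ and $0<\eta<1/2$,
\begin{equation}\label{Weyl}
\Bigl|\sum_{m\in I}\omega_L(m)e(\alpha m)\Bigr|\geq\eta
\ \Longrightarrow\ \|q\alpha\|\leq\eta^{-C}/L\ \text{ for some }1\leq q\leq\eta^{-C}.
\end{equation}

\subsection{The inverse theorem for polynomial corners}\label{Sec:KKL}
Write $[N]=\{0,\dots,N-1\}$.

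\begin{thm}[Kravitz, Kuca and Leng {\cite[Theorem 1.2]{KKL}}]\label{KKL}
Let $0<\delta<1/10$ and $N\geq\exp(\log^C(1/\delta))$. Let $h_0,h_1,h_2$ be $1$-bounded and supported on $[N]^2$. If
\[\Bigl|\sum_{x,y}\E_{n\in[(N/\beta)^{1/D}]}h_0(x,y)h_1(x+P(n),y)h_2(x,y+P(n))\Bigr|\geq\delta N^2,\]
then $|\sum_{x,y}h_0(x,y)a(x)b(y)|\geq\exp(-\log^C(1/\delta))N^2$ for some $1$-bounded $a,b$.
\end{thm}

Here and in Section \ref{Sec:Unbounded}, inner products and norms on $\Z^2$ refer to $L^{-2}$ times counting measure. We let $\|f\|_\square$ be the supremum of $|\langle f,a\otimes b\rangle|$ over complex $1$-bounded $a,b$.

\begin{cor}\label{KKL2}
Let $f,F,G$ be $1$-bounded functions on $\Z^2$, with $f$ supported on a square of side $L\geq\exp(\log^C(1/\delta))$, where $0<\delta<1/10$. If $|\langle f,A_{\omega_L}\rangle|\geq\delta$, then $\|f\|_\square\geq\exp(-\log^C(1/\delta))$.
\end{cor}

\begin{proof}
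By partial summation, the hypothesis holds with $c\delta$ for the uniform average over $n\in[N']$, for some $N'\asymp L^{1/D}$. Put $N=\beta N'^D$ and cut the support of $f$ into squares of side about $c'\delta N$. One of them contributes at least $c\delta$ times its area. Reflect and translate it to the lower corner of $[N]^2$, and restrict the other two functions, written in the coordinates of Theorem \ref{KKL}, to $[N]^2$. This affects a proportion $O(c'\delta+1/N')$ of the $n$. For small $c'$, Theorem \ref{KKL} applies with $c\delta^3$ in place of $\delta$.
\end{proof}

\subsection{Matrix energies}
For a positive semidefinite matrix $Z$ let $\Phi(Z)=\tr Z^{3/2}$. On the matrices with a given range, $\Phi$ is smooth and has a positive definite Hessian $\mathfrak h_Z(\cdot,\cdot)$. We write $\mathfrak h_Z(E)=\mathfrak h_Z(E,E)$.

\begin{thm}[{\cite[Section 3]{O1}}]\label{matrix}
The following hold in every dimension.
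\begin{enumerate}
\item If $Z\leq aZ'$ with $a\geq1$, then $\mathfrak h_{Z'}(E)\leq a^{1/2}\mathfrak h_Z(E)$ for all Hermitian $E$ with range in that of $Z$.
\item For rectangular matrices $R(t)=R+tE$, the difference between $\Phi(R(1)^*R(1))$ and $\Phi(R^*R)$ has modulus at most
\[3\max_{0\leq t\leq1}\sum_{i,j}|E_{ij}|\,\|\mathrm{row}_iR(t)\|_2\,\|\mathrm{col}_jR(t)\|_2.\]
\item Let $Y_v\colon\mathcal H_{v+1}\to\mathcal H_v$ for $v\in\Z/3\Z$, let $R_v=[\,Y_v\ \ Y_{v-1}^*\,]$, and let $\Delta_v$ be Hermitian on $\mathcal H_v$. Then
\[|\tr(\Delta_0Y_0\Delta_1Y_1\Delta_2Y_2)|\leq\tfrac53\max_v\|\Delta_v\|_{\rm op}\sum_v\mathfrak h_{R_v^*R_v}(R_v^*\Delta_vR_v).\]
\end{enumerate}
\end{thm}

For $1<p\leq2$, the Schatten norm satisfies $\frac12(\|A+B\|_p^2+\|A-B\|_p^2)\geq\|A\|_p^2+(p-1)\|B\|_p^2$ by \cite{BCL}. For a random matrix $Z$, take $A+B=Z$ and $A-B=\E Z$. Jensen's inequality then gives
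\begin{equation}\label{convex}
\tfrac{p-1}2\,\E\|Z-\E Z\|_p^2\leq\E\|Z\|_p^2-\|\E Z\|_p^2.
\end{equation}

\section{Building the periodic model}\label{Sec:Model}

For large $w$ define
\[J(w)=\bigl\lceil\exp\sqrt{\log w}\,\bigr\rceil,\qquad W(w)=\prod_{p\leq w}p^{J(w)},\]
so that $\log W(w)=w^{1+o(1)}$. Put $w_j=\exp(1.005^j)$, $W_j=W(w_j)$ and $K_j=\lceil w_j^{1.01}\rceil$; only large $j$ matter. For $K_j\leq k<K_{j+1}$ let $\nu^{(k)}=\nu_{W_j}$. Its period is $2^{o(k)}$. The goal of this section is the following.

\begin{thm}\label{model}
For every real Schwartz function $\varphi$, the averages $A_{\varphi_{2^k}\nu^{(k)}}$ converge $\mu$-a.e. as $k\to\infty$.
\end{thm}

\subsection{Linear averages and sparse test functions}\label{Sec:Linear}
Let $g_s$ be the centered Gaussian density of variance $s$. We call a real function $\varphi$ \emph{admissible} if $\varphi=b*g_3$ with $b\in C_c^\infty(\R)$, and $\int t\varphi=\int t^2\varphi=0$. Admissible functions are dense in $L^1(\R)$. Indeed, the Fourier transform of $g_3$ has no zeros, and the two moments can be corrected by two distant bumps of small mass. For admissible $\varphi$, the function $-\frac12(t\varphi)'$ has the form $b_1*g_3$ and has three vanishing moments. So $b_1=a'''$ with $a\in C_c^\infty(\R)$, and
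\begin{equation}\label{three}
\partial_s\varphi_{\sqrt s}=s^{1/2}a_{\sqrt s}*g_s'*g_s'*g_s'.
\end{equation}

Let $\Z_*=\Z\times\{1,\dots,Q\}$, with points $\bx=(x,r)$. For periodic $F,G\colon\Z_*\times\Z\to[-1,1]$ and a function $E$ on $\Z_*^2$, put
\begin{align*}
B_L(\bx,\by)&=\sum_z\varphi_L(x+y+z)F(\bx,z)G(\by,z),\\
\mathcal M_LE(\bx,\by)&=\frac1Q\sum_{\bx'}g_{4L^2}(x-x')E(\bx',\by)+\frac1Q\sum_{\by'}g_{4L^2}(y-y')E(\bx,\by').
\end{align*}

\begin{prop}\label{sparse}
Let $\varphi$ be admissible and $1\leq L_0<\dots<L_n$. Let $H_1,\dots,H_n\colon\Z_*^2\to[-1,1]$ be periodic, and put $H_0=H_{n+1}=0$. Let $E_i$ be the indicator of the union of the supports of $H_i$ and $H_{i+1}$, and let
\[\mathcal N=\sum_{i=0}^n\E\,|H_{i+1}-H_i|\,(\mathcal M_{L_i}E_i)^{1/2}.\]
Then for every $\lambda>0$, with $C$ independent of $Q$,
\[\Bigl|\sum_{i=1}^n\E\,H_i(B_{L_i}-B_{L_{i-1}})\Bigr|\leq C\bigl(\lambda^{-1}+(\lambda+\lambda^2)\mathcal N\bigr).\]
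\end{prop}

\begin{proof}
We follow the heat flow argument of \cite{O1}, keeping track of supports. Work modulo a common period $M$, with periodized kernels. The variables $\bx,\by,z$ then run over finite sets $\Omega_0,\Omega_1,\Omega_2$, whose points get mass $1/Q$, $1/Q$ and $1$ respectively.

Given centers $p\in(\R/M\Z)^3$ and variances $\sigma_v\geq1$, the \emph{weight} $m_v$ of a point of $\Omega_v$ at position $x$ is its mass times $g_{\sigma_v}(x-p_v)$. Each $\Omega_v$ has total weight at most $2$. For a fixed $H$, let $Y_0,Y_1,Y_2$ be the matrices of $\lambda H,G,F$, indexed by $\Omega_v\times\Omega_{v+1}$, with each entry multiplied by the square roots of the weights of its row and column. Form $R_v$ as in Theorem \ref{matrix}, and write
\[\langle\Psi\rangle=M^{-2}\int\Psi(p)\,g_s(p_0+p_1+p_2)\,dp.\]

{\bf First part: dissipation.}
Fix $v$, and take $\sigma_v=s$ and $\sigma_{v\pm1}=2s$. Let $Z=R_v^*R_v$, $Z'=R_vR_v^*$ and $\mathsf e=\Phi(Z)=\Phi(Z')$. The matrix $Z$ is linear in the weights on $\Omega_v$. Also $Z'=Z'_++Z'_-$, with one term for each block of $R_v$, and $Z'_\pm$ is linear in the weights on $\Omega_{v\pm1}$. In each case, varying those weights does not change the range.

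Let $\partial_v$ and $\partial_\pm$ be the derivatives in $p_v$ and $p_{v\pm1}$, and put $V_v=\mathfrak h_Z(\partial_vZ)$ and $V_\pm=\mathfrak h_{Z'}(\partial_\pm Z')$. Since the weights solve the heat equation, the chain rule gives
\begin{align*}
2\partial_s\mathsf e&=\partial_v^2\mathsf e-V_v+2\sum_\pm(\partial_\pm^2\mathsf e-V_\pm),\\
\partial_+\partial_-\mathsf e&=\mathfrak h_{Z'}(\partial_+Z',\partial_-Z')\leq\tfrac12(V_++V_-).
\end{align*}
After integration by parts, all second derivatives of $\mathsf e$ in the centers have the same average, and differentiating $g_s$ in $s$ produces that average once more. Hence
\[2\partial_s\langle\mathsf e\rangle=6\langle\partial_+\partial_-\mathsf e\rangle-\langle V_v\rangle-2\langle V_++V_-\rangle.\]
The same identity applies to $\mathsf e_\pm=\Phi(Z'_\pm)$, whose mixed derivative vanishes. With Theorem \ref{matrix}(1), it gives $\langle V_\pm\rangle\leq-\partial_s\langle\mathsf e_\pm\rangle$. Therefore
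\[\langle V_v\rangle\leq-\partial_s\langle2\mathsf e+\mathsf e_++\mathsf e_-\rangle.\]
Let $\mathcal E(s,H)\geq0$ be the sum over $v$ of $\langle2\mathsf e+\mathsf e_++\mathsf e_-\rangle$. Since $\Phi(Z)\leq(\tr Z)^{3/2}$, we have $\mathcal E(s,0)\leq C$.

Now take all three variances equal to $2s$. Let $\Delta_v$ be diagonal with entries $g_s'(x-p_v)/g_{2s}(x-p_v)=O(s^{-1/2})$. By \eqref{three} and $|a|\leq Cg_1$,
\[\lambda|\partial_s\E HB_{\sqrt s}|\leq Cs^{1/2}\bigl\langle|\tr(\Delta_0Y_0\Delta_1Y_1\Delta_2Y_2)|\bigr\rangle.\]
For the present $R_v$ and the earlier $Z$, we have $R_v^*\Delta_vR_v=-\partial_vZ$ and $Z\leq\sqrt2R_v^*R_v$. So Theorem \ref{matrix}(3) and (1) give
\[\lambda|\partial_s\E HB_{\sqrt s}|\leq C\sum_v\langle V_v\rangle\leq-C\partial_s\mathcal E(s,H).\]

{\bf Second part: changing $H$.}
Integrate over $[L_{i-1}^2,L_i^2]$ with $H=H_i$, and sum in $i$. Then $\lambda$ times the quantity to be estimated is at most
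\[C+C\sum_{i=0}^n|\mathcal E(L_i^2,H_{i+1})-\mathcal E(L_i^2,H_i)|.\]
Consider $R_0$, or one of its blocks, along the segment from $H_i$ to $H_{i+1}$. Row $\bx$ has norm at most $C(1+\lambda)m_0(\bx)^{1/2}$. Column $\by$ has norm at most $\lambda m_1(\by)^{1/2}(\sum_{\bx'}m_0(\bx')E_i(\bx',\by))^{1/2}$. By Theorem \ref{matrix}(2), its energy changes by at most
\[C\lambda^2(1+\lambda)\sum_{\bx,\by}|H_{i+1}-H_i|\,m_0(\bx)m_1(\by)\Bigl(\sum_{\bx'}m_0(\bx')E_i(\bx',\by)\Bigr)^{1/2}.\]
Integrate in $p_2$ and $p_1$, and use Jensen's inequality in $p_0$. The result is at most $C\lambda^2(1+\lambda)$ times the $i$-th term of $\mathcal N$. The matrix $R_1$ is treated symmetrically, and $R_2$ does not involve $H$.
\end{proof}

\begin{cor}\label{linear}
If $\varphi$ is admissible and $W$ is fixed, then $A_{\varphi_{2^k}\nu_W}$ converges $\mu$-a.e.
\end{cor}

\begin{proof}
Take $Q=1$. At each point choose at most $n_0$ disjoint intervals of scales, each with a sign, and let the $H_i$ encode this choice. Then $\mathcal N\leq Cn_0$. With $\lambda=n_0^{-1/2}$, we find that the largest sum of $n_0$ absolute increments of $A_{\varphi_{L_i}}$ has mean at most $C\sqrt{n_0}$. This transfers to $X$, whereas divergence on a set of positive measure would make the mean grow linearly in $n_0$. So $A_{\varphi_{L_i}}$ converges a.e. along every increasing sequence of scales. Up to a uniform error $o(1)$, $A_{\varphi_{2^k}\nu_W}$ is a finite combination of such averages for $S^W$ and $T^W$.
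\end{proof}

\subsection{Grids inside the values of $P$}
In this subsection and in Proposition \ref{large}, $w$ is large, $V>1$ has all its prime factors in $(w,w^2]$, and
\[u=\nu_V-1,\qquad Q=\lfloor(\log w)^{1/3}\rfloor.\]
The letters $\xi,\eta,\zeta$ denote residues modulo $V$.

\begin{lem}\label{cut}
For real $1$-bounded $b,b'$,
\[\E_{\xi,\eta}\bigl|\E_\zeta\,u(\xi+\eta+\zeta)b(\xi,\zeta)b'(\eta,\zeta)\bigr|^2\leq Cw^{-1/2}.\]
\end{lem}

\begin{proof}
Open the square with variables $\zeta$ and $\zeta+h$, and write $u(m)u(m+h)=\sum_\theta\mathsf m(\theta,h)e(\theta m)$. The term $\theta=0$ is $\sum_\alpha|\wh u(\alpha)|^2e(\alpha h)$. By Parseval in $\zeta$, it contributes at most $\max|\wh u|^2\leq C/w$. By Parseval in $\xi$ and $\eta$, the other terms contribute at most $\E_h\max_{\theta\neq0}|\mathsf m(\theta,h)|$.

Put $\rho_p=1+X_p+s_p$, which is nonnegative and has mean $1$. Use Lemma \ref{local}(2) at one prime dividing the denominator of $\theta$, and bound the other local factors by $\rho_p$. This gives
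\[\max_{\theta\neq0}|\mathsf m(\theta,\cdot)|\leq Cw^{-1/2}\Bigl(1+\prod_p\max(\rho_p,\tfrac12)\Bigr)+\sum_ps_p\prod_{p'\neq p}\rho_{p'}.\]
By Chebyshev's inequality, $\E\max(\rho_p,\frac12)\leq1+C/p$. The factors are independent and $\sum_{w<p\leq w^2}1/p\leq C$, so the mean is at most $Cw^{-1/2}$.
\end{proof}

\begin{lem}\label{grid}
There are random residues $\xi_1,\dots,\xi_Q,\eta_1,\dots,\eta_Q$ modulo $V$, with law invariant under permutations of the $\xi$'s and of the $\eta$'s, such that:
\begin{enumerate}
\item each $\xi_r+\eta_{r'}$ has density $\nu_V$;
\item the nontrivial Fourier coefficients of the laws of $\xi_2-\xi_1$ and $\eta_2-\eta_1$ are at most $4w^{-1/3}$ in modulus.
\end{enumerate}
\end{lem}

\begin{proof}
By taking products, it suffices to treat $V=p^a$. Give uniformly distributed $\xi$'s and $\eta$'s the weight $\prod_{r,r'}\nu'(\xi_r+\eta_{r'})$. The Fourier coefficients of $\nu'-1$ are $O(p^{-1/2})$. So when $\xi_r$ and $\eta_{r'}$ are both averaged, their factor can be replaced by $1$ at a cost $O(D^{Q^2}p^{-1/2})$.

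Fix $\xi_1,\eta_1$ and do this for all $r,r'\geq2$. The remaining factors, apart from $\nu'(\xi_1+\eta_1)$, average to $(\E\nu')^{2Q-2}$. Hence the weighted density of $\xi_1+\eta_1$ lies between $(1-\delta)\nu'$ and $(1+\delta)\nu'$, where $\delta=p^{-1/3}$. Replacing all the factors shows that the weighted Fourier coefficients in (2) are at most $\delta$.

Divide the weight by $1+\delta$. The density of $\xi_1+\eta_1$ is now at most $\nu_V$, and the deficit has mass at most $3\delta$. Complete the measure with the configurations $\xi_1=\dots=\xi_Q=t$, $\eta_1=\dots=\eta_Q=0$, where $t$ is distributed according to the deficit.
\end{proof}

\subsection{Convergence of the model}
For periodic $F,G\colon(\Z\times\Z/V\Z)^2\to[-1,1]$ and a function $\varrho$ on $\Z/V\Z$, put
\[B_L^\varrho(x,\xi,y,\eta)=\sum_z\varphi_L(x+y+z)\,\E_\zeta\,\varrho(\xi+\eta+\zeta)F(x,\xi,z,\zeta)G(y,\eta,z,\zeta).\]

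\begin{prop}\label{large}
If $\varphi$ is admissible and $1\leq L_0<\dots<L_n$, then $\E\max_i|B^u_{L_i}|\leq C(\log w)^{-1/36}$.
\end{prop}

\begin{proof}
Write $B_i=B^u_{L_i}$, $B_{-1}=0$ and $\epsilon=Q^{-1/12}$. Define
\[\Theta(x,z,\eta)=\max_{|a|,|b|\leq1}|\E_{\xi,\zeta}\,a(\xi)b(\zeta)u(\xi+\eta+\zeta)F(x,\xi,z,\zeta)|,\]
with $a,b$ real. Then $\Theta\leq2$, and $\E_\eta\Theta\leq Cw^{-1/4}$ by Lemma \ref{cut}. Also $\E_\xi|B_i|\leq\sum_z|\varphi_{L_i}(x+y+z)|\Theta(x,z,\eta)$. The Hardy--Littlewood inequality in $z$ gives
\begin{equation}\label{fiber}
\bigl\|\max_i\E_\xi|B_i|\bigr\|_2\leq Cw^{-1/8}.
\end{equation}

Call a point \emph{bad} if $\max_i|B_i|>2\epsilon$. At a bad point, let $\tau$ be the first $i$ with $|B_i|>2\epsilon$. Let $\tau'$ be the first $i>\tau$ with $|B_i|\leq\epsilon$, or $n$ if there is none. Put $H_i=\operatorname{sgn}(B_\tau)1_{\tau<i\leq\tau'}$ at bad points, and $H_i=0$ elsewhere. Then
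\begin{equation}\label{bad}
\epsilon\,\E1_{\rm bad}\leq\E|B_n|+\Bigl|\sum_i\E H_i(B_i-B_{i-1})\Bigr|.
\end{equation}
Define $E_i$ as in Proposition \ref{sparse}. Then $E_i\leq\epsilon^{-1}(|B_{i-1}|+|B_i|)$, and $E_i$ is the difference of the indicators of two sets that increase with $i$.

We estimate the last sum in \eqref{bad} separately for $\varrho=\nu_V$ and $\varrho=1$. Take the grid of Lemma \ref{grid} in the first case, and independent uniform residues in the second. Add a uniform $\xi_0$ to all the $\xi_r$ and an independent uniform $\eta_0$ to all the $\eta_r$, and set $\zeta=-\xi_0-\eta_0$. Each triple $(\xi_r,\eta_{r'},\zeta)$ now has density $\varrho(\xi+\eta+\zeta)$. So the sum is the expectation of the one in Proposition \ref{sparse}, formed with the restrictions of $F,G,H_i$ to the grid.

We bound the expectation of $\mathcal N$. Let $\Pi$ average the variable $\xi$ over shifts distributed like $\xi_2-\xi_1$. This shift is independent of $(\xi_1,\eta_1)$. Given $(\xi_1,\eta_1)$, the first half of $\mathcal M_{L_i}E_i$ therefore has expectation at most
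\begin{equation}\label{half}
\frac2Q+\sum_{x'}g_{4L_i^2}(x-x')\,\Pi E_i(x',\xi_1,y,\eta_1).
\end{equation}
For any chain $\mathcal C$ of subsets of $\Z/V\Z$ we have
\[\bigl\|\max_{I\in\mathcal C}|\Pi1_I-\E1_I|\bigr\|_2\leq Cw^{-1/6}.\]
To see this, extend $\mathcal C$ to a maximal chain and choose $O(w^{1/6})$ members with gaps in density at most $2w^{-1/6}$. Apply Lemma \ref{grid}(2) to these members, and the positivity of $\Pi$ between them.

Together with \eqref{fiber}, this gives $\|\max_i\Pi E_i\|_2\leq C\epsilon^{-1}w^{-1/8}$. By the Hardy--Littlewood inequality in $x$, the maximum of \eqref{half} over $i$ has mean at most $C/Q$. The second half of $\mathcal M_{L_i}E_i$ is symmetric. At each point $\sum_i|H_{i+1}-H_i|\leq2$, so Jensen's inequality gives $\E\mathcal N\leq CQ^{-1/2}$.

With $\lambda=Q^{1/6}$, the right side of \eqref{bad} is at most $CQ^{-1/6}$. As $|B_i|\leq C$, we conclude that $\E\max_i|B_i|\leq CQ^{-1/12}$.
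\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
For Schwartz $\varphi$ we have $\sum_m|\varphi_{2^k}(m)|\nu^{(k)}(m)\to\|\varphi\|_1$. So we may assume that $\varphi$ is admissible. Write $W_{j+1}=W'V$, where $W'$ contains the primes up to $w_j$ and $V$ the others. Then
\[\nu_{W_{j+1}}-\nu_{W_j}=(\nu_{W'}-\nu_{W_j})+\nu_{W'}(\nu_V-1).\]
The first term has mean modulus at most $Ce^{-cJ(w_j)}$, by \eqref{tail}.

For the second, split $x,y,z$ into quotients and remainders modulo $W_{j+1}$. Dropping the remainders from the argument of $\varphi_{2^k}$ costs $O(W_{j+1}2^{-k})$. Fix the residues of $x$ and $y$ modulo $W'$. What remains is a convex combination, over the residue of $z$ modulo $W'$, of averages $B^u_L$ with $L=2^k/W_{j+1}$. Proposition \ref{large} and transference give
\[\int\sup_{k\geq K_{j+1}}\bigl|A_{\varphi_{2^k}(\nu_{W_{j+1}}-\nu_{W_j})}\bigr|\,d\mu\leq C\cdot1.005^{-j/36}.\]
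This is summable in $j$. Hence $\sup_{k\geq K_j}|A_{\varphi_{2^k}\nu^{(k)}}-A_{\varphi_{2^k}\nu_{W_j}}|\to0$ in $L^1(\mu)$ as $j\to\infty$, and Corollary \ref{linear} finishes the proof.
\end{proof}

\section{Pointwise results}\label{Sec:Pointwise}

Fix a nonnegative $\varphi\in C_c^\infty((0,\infty))$, with polynomial kernels $\omega_L$. Let $w$ be large, $J=J(w)$ and $W=W(w)$. Let $K$ be an integer with $w^{1.01}\leq K\leq w^{1.02}$. Thus $w\geq K^{0.98}$, $J=K^{o(1)}$ and $W=2^{o(K)}$. Theorem \ref{THM:1} will follow from Theorem \ref{model} and the next comparison.

\begin{thm}\label{compare}
There is $c_0\in(0,1/2)$ such that, for all arrays,
\[\Bigl\|\max_{K\leq k\leq(1+c_0)K}\bigl|A_{\omega_{2^k}}-A_{\varphi_{2^k}\nu_W}\bigr|\Bigr\|_2\leq K^{-0.01}.\]
\end{thm}

\subsection{The primes missing from the model}
Let $\mathcal P$ be the set of primes in $(w,e^J]$, and use Lemma \ref{local} with $a=J$. Put
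\[v=\sum_{d\subset\mathcal P,\ 1\leq|d|\leq J}\ \prod_{p\in d}b_p.\]
The supremum of $|v|$, the number of its frequencies and their denominators are all at most $\exp(K^{o(1)})$.

In this subsection and the next, we fix an integer $r$ and put $u(m)=v(Wm+r)$. Since $W$ is prime to $\mathcal P$, this substitution preserves properties (1)--(3) of Lemma \ref{local}, and we keep their notation. Write
\[u(m)u(m+h)=\sum_\theta\mathsf m(\theta,h)e(\theta m).\]
Call a frequency \emph{low} if its denominator is a prime in $(w,K^{1.1}]$. Put $\gamma(\theta)=Cw^{-1/2}$ for low $\theta$, and $\gamma(\theta)=CK^{-0.55}$ otherwise. By Lemma \ref{local}(2), $|\wh u(\theta)|\leq\gamma(\theta)$. Although $u$ can be very large, its pair correlations obey nearly the same bound.

\begin{lem}\label{pair}
For $\theta\neq0$ we have $|\mathsf m(\theta,h)|\leq K^{0.01}(\gamma(\theta)+\sigma(h))+\mathsf r(h)$. Here $\sigma$ is a sum of nonnegative functions with periods at most $\exp(K^{o(1)})$ and total mean at most $C/w$. The function $\mathsf r\geq0$ has average at most $K^{-2}$ on every interval of length at least $2^{K/4}$.
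\end{lem}

\begin{proof}
Put $\Sigma_1=\sum_{\mathcal P}X_p$, $\Sigma_2=\sum_{\mathcal P}X_p^2$ and $Y=|\Sigma_1|+\Sigma_2$. Let
\[\Psi=\min_{0<\rho\leq1}\rho^{-J}e^{\rho Y}.\]
We bound elementary symmetric polynomials in the manner of \cite{GY}. For complex $t$ we have $|1+tX_p|\leq\exp(X_p\operatorname{Re}t+|t|^2X_p^2/2)$. By Cauchy's formula on $|t|=\rho$, an elementary symmetric polynomial of degree at most $J$, in all but $l$ of the $X_p$, has modulus at most $C^l\Psi$.

Let $d_0$ be the set of primes dividing the denominator of $\theta$; we may assume $d_0\subset\mathcal P$ and $|d_0|\leq2J$. The contribution of a pair of sets $d,d'$ to $\mathsf m(\theta,h)$ factors over the primes. It vanishes unless $d\setminus d_0=d'\setminus d_0$, and each prime in this common set gives a factor $X_p+s_p$. A prime of $d_0$ lies in $d$, in $d'$ or in both, and the three possible factors have total modulus at most $C\gamma_p+s_p$.

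Once the choices on $d_0$ are fixed, the sum over $d\setminus d_0$ consists of at most $J+1$ elementary symmetric polynomials in the $X_p+s_p$. Expanding them in the $s_p$, we obtain
\[|\mathsf m(\theta,\cdot)|\leq(J+1)\Psi\,(\gamma(\theta)+\sigma),\qquad\sigma=\sum_{1\leq|d|\leq3J}C^{|d|}\prod_{p\in d}s_p.\]
The function $\sigma$ has the stated properties.

Let $A=300$. For $y\geq0$ and an integer $N\geq1$, taking $\rho=\min(1,N/y)$ shows that $\min_\rho\rho^{-N}e^{\rho y}\leq e\sum_{n\leq N}(ey)^n/n!$. Bounding odd terms by their even neighbors, we get
\[\Psi^A\leq C\sum_{n\leq AJ+1,\ n\text{ even}}\frac{C^n(\Sigma_1^n+\Sigma_2^n)}{n!}.\]
The right side is a combination of monomials in the $X_p$, with periods and total size $\exp(K^{o(1)})$. Restrict $h$ to an interval of length at least $2^{K/4}$ and to one class modulo $\prod_{p\in d}p^J$, where $|d|\leq3J$. Up to $o(1)$, the average of the right side is then the one in which the $X_p$ with $p\notin d$ are independent. By Lemma \ref{local}(3), $\E e^{\pm CX_p}$ and $\E e^{CX_p^2}$ are $1+O(1/p)$. So the average of $\Psi^A$ is at most
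\[C^{|d|+1}\prod_{p\leq e^J}(1+C/p)=C^{|d|}K^{o(1)}.\]

Let $\mathsf r=(J+1)\Psi(1+\sigma)$ where $(J+1)\Psi>K^{0.01}$, and $\mathsf r=0$ elsewhere. By Markov's inequality on each of these classes, the average of $\mathsf r$ is at most $K^{-0.01(A-1)+o(1)}\prod_{\mathcal P}(1+C/p^2)\leq K^{-2}$.
\end{proof}

\subsection{A square function with many frequencies}
For an array $F$ put $F_{z,h}(x)=F(x,z)F(x,z+h)$. The sum in the next lemma is trivially $O(n\,\E\varpi)$, and the saving over this bound is the key to the comparison.

\begin{lem}\label{shells}
Let $2\leq L_0<\dots<L_n$ be powers of two, and let $\Sigma\subset\R/\Z$ be nonempty and $1/L_0$-separated. Let $\varpi\geq0$ have period $q$, and let $q\leq H_1\leq\dots\leq H_n$. Then
\[\sum_{j=1}^n\E_{|h|\leq H_j}\varpi(h)\,\E_z\sum_{1/L_j<\operatorname{dist}(\xi,\Sigma)\leq1/L_{j-1}}|\wh{F_{z,h}}(\xi)|^2\leq C\sqrt{n\log(2|\Sigma|)}\;\E\varpi.\]
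If $\Sigma$ is a group, the sum is at most $C\,\E\varpi$.
\end{lem}

\begin{proof}
We may assume $\varpi=q1_{h\equiv h_0\ (q)}$. Choose random intervals $I_1\subset\dots\subset I_n$, where $|I_j|\in[4H_j,8H_j)$ is $q$ times a power of two. The largest is placed uniformly, modulo a period, and each $I_j$ is a uniformly chosen tile of $I_{j+1}$. Choose $\zeta$ uniformly modulo $q$. Let $\beta_j$ be the average of the uniform measures on the classes $\zeta$ and $\zeta+h_0$ in $I_j$. Independently, choose in the same way intervals $I'_0\subset\dots\subset I'_n$ with $|I'_i|=L_i/2$.

Put $\Gamma_j(x,x')=\int F(x,z)F(x',z)\,d\beta_j(z)$, which is a martingale as $j$ decreases. With $\Pi(m)=\sum_{\theta\in\Sigma}e(\theta m)$, define
\begin{align*}
\Xi(i,j)&=\E\iint\sum_{\theta\in\Sigma}\bigl|\E_{x\in I'_i}F(x,z)F(x,z')e(-\theta x)\bigr|^2d\beta_j(z)\,d\beta_j(z')\\
&=\E\,\E_{x,x'\in I'_i}\Pi(x'-x)\Gamma_j(x,x')^2.
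\end{align*}
By the large sieve, $0\leq\Xi\leq3$.

Averaging over $I_i'$ in the first line produces the multiplier $\sum_\theta\mathcal F_{L_i/2}(\xi-\theta)$, where $\mathcal F_\ell(\xi)=|\E_{x\in[\ell]}e(\xi x)|^2$. Now $\mathcal F_\ell-\mathcal F_{2\ell}=\mathcal F_\ell\sin^2(\pi\ell\xi)$ is nonnegative, and is at least $2/\pi^2$ when $\frac14<\ell\|\xi\|\leq\frac12$. Also, under $\E\,\beta_j\otimes\beta_j$ the point $z$ is uniform and independent of $z'-z$, and each $h\equiv h_0$ with $|h|\leq H_j$ has probability at least $cq/H_j$. So the sum in the lemma is at most $C$ times
\begin{multline*}
\sum_{j=1}^n\bigl(\Xi(j-1,j)-\Xi(j,j)\bigr)\\
=\Xi(0,1)-\Xi(n,n)-\sum_{j=1}^{n-1}\E\,\E_{x,x'\in I'_j}\Pi(x'-x)\Delta_j(x,x')^2,
\end{multline*}
where $\Delta_j=\Gamma_j-\Gamma_{j+1}$. If $\Sigma$ is a group, then $\Pi\geq0$ and we are done.

In general, regard kernels as operators on $L^2(I'_j)$ with the uniform probability measure. Let $p$ be conjugate to $p'=2+\log|\Sigma|$. The operator $\Pi$ has norm at most $3$ and rank at most $|\Sigma|$, so its Schatten norm satisfies $\|\Pi\|_{p'}\leq3e$. Entrywise multiplication by $\Gamma_j$ or $\Gamma_{j+1}$ is an average of two-sided multiplications by $1$-bounded functions, so it contracts $\|\cdot\|_p$. The $j$-th term of the last sum therefore has modulus at most $C\,\E\|\Delta_j\|_p$.

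Let $\mathcal E(i,j)\in[0,1]$ be $\E\|\Gamma_j\|_p^2$, computed on $L^2(I_i')$. We have $\Gamma_j=\mathsf F\mathsf F^*$, where $\mathsf F\colon L^2(\beta_j)\to L^2(I_i')$ has kernel $F$. The operator $\mathsf F^*\mathsf F$ has the same Schatten norms and is linear in the measure on $I_i'$. By convexity, $\mathcal E(i,j)$ is nonincreasing in $i$. Hence \eqref{convex} gives
\[\tfrac{p-1}2\,\E\|\Delta_j\|_p^2\leq\mathcal E(j,j)-\mathcal E(j,j+1)\leq\mathcal E(j,j)-\mathcal E(j+1,j+1).\]
So $\sum_j\E\|\Delta_j\|_p^2\leq2p'$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

In the next statement and its proof we abbreviate $\phi^i=\phi_{2^i}$.

\begin{prop}\label{square}
Let $\phi$ lie in a bounded set of real Schwartz functions. For integers $K/2\leq i_0<\dots<i_n\leq i_0+K$ and all arrays,
\[\|A_{\phi^{i_0}u}\|_2^2+\sum_{j=1}^n\|A_{\phi^{i_j}u}-A_{\phi^{i_{j-1}}u}\|_2^2\leq CK^{-0.03}.\]
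\end{prop}

\begin{proof}
{\bf First part: a quadratic form.}
Split the primes in $(w,K^{1.1}]$ into at most $K^{0.2}$ sets of size at most $K^{0.9}$. Let $V$ run over the products of these sets, so that $V=2^{o(K)}$. Let $\Sigma_u$ be the set of frequencies of $u$, and define
\[U(m,m+h)=\sum_{\theta\neq0}\mathsf m(\theta,h)e(\theta m)+\frac Cw\sum_VV1_{V\mid h}+CK^{-1.1}\sum_{\alpha\in\Sigma_u}e(\alpha h).\]
We have $\mathsf m(0,h)=\sum_\alpha|\wh u(\alpha)|^2e(\alpha h)$ and $|\wh u|\leq\gamma$. So $U-u\otimes u$ is a nonnegative combination of the functions $e(\alpha h)$.

For $\mathsf K\in\ell^1(\Z^2)$ put
\[\mathcal B(\mathsf K)=\sum_{m,h}(\mathsf KU)(m,m+h)\,\E_{x,y}F_{m-x-y,h}(x)G_{m-x-y,h}(y).\]
On real kernels, $\mathcal B(\kappa\otimes\kappa')$ is a positive semidefinite symmetric form. Its seminorm satisfies $\|\kappa\|_*\geq\|A_{\kappa u}\|_2$, so it suffices to estimate $\|\cdot\|_*$.

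Let $\widetilde{\mathsf K}(\xi,h)=\sum_m\mathsf K(m,m+h)e(\xi m)$. By Fourier inversion, a term $a(h)e(\theta m)$ of $U$ contributes
\begin{equation}\label{Fourier}
\sum_ha(h)\,\E_z\sum_\xi\wh{F_{z,h}}(\xi)\,\wh{G_{z,h}}(\xi)\,e(-\xi z)\,\widetilde{\mathsf K}(\xi+\theta,h).
\end{equation}
Call $\mathsf K$ \emph{standard} if it is a sum of $O(1)$ products $\psi^i\otimes\tilde\psi^{i'}$, where $i,i'\geq K/3$ and $\psi,\tilde\psi$ lie in a bounded set of Schwartz functions with spectra in $[-C,C]$. For such $\mathsf K$ and each $\xi$, at most one $\theta$ contributes to \eqref{Fourier}. By the large sieve, the last term of $U$ contributes $O(K^{-1.1})$. Since $\sum_\xi|\wh{F_{z,h}}\wh{G_{z,h}}|\leq1$, Lemma \ref{pair} gives
\begin{equation}\label{single}
\|\psi^i\|_*^2\leq K^{-0.03}
\end{equation}
for such $\psi$ and $i$.

{\bf Claim.} Let $K/3\leq k_0<\dots<k_n$ be integers with $n\leq2K$. Let $\mathsf K_1,\dots,\mathsf K_n$ be standard, with
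\[|\widetilde{\mathsf K}_j(\xi,h)|\leq C\min(1,2^{k_j}\|\xi\|)\,1_{\|\xi\|\leq C2^{-k_{j-1}}}\;2^{-k_j}(1+2^{-k_j}|h|)^{-3}.\]
Then $\sum_j|\mathcal B(\mathsf K_j)|\leq K^{-0.03}$.

Indeed, the assumed bound is at most
\[C\sum_{l\geq-C}\sum_{l'\geq0}2^{-l-2l'}\,1_{2^{-k_j-l}<\|\xi\|\leq2^{-k_{j-1}-l}}\;\frac{1_{|h|\leq2^{k_j+l'}}}{2^{k_j+l'}}.\]
Insert this in \eqref{Fourier}, use $2|\wh F\wh G|\leq|\wh F|^2+|\wh G|^2$ and Lemma \ref{pair}, and apply Lemma \ref{shells} for each $l,l'$. The contributions are as follows.
\begin{itemize}
\item The terms $K^{0.01}\gamma(\theta)$ with $\theta$ low are covered by the groups $\Sigma=V^{-1}\Z/\Z$. They give $O(K^{0.21}w^{-1/2})$.
\item For the other terms $K^{0.01}\gamma(\theta)$, and for $K^{0.01}\sigma$, let $\Sigma$ be the set of all the $\theta$. Then $\log|\Sigma|\leq K^{o(1)}$, and these terms give at most $K^{0.01}(K^{-0.55}+w^{-1})K^{1/2+o(1)}=K^{-0.04+o(1)}$.
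\item The second term of $U$, with $\Sigma=\{0\}$, gives $O(K^{0.2}/w)$.
\item The term $\mathsf r$ and the last term of $U$ are estimated for each $j$ separately. In total they give $O(K^{-0.1})$.
\end{itemize}
This proves the claim.

{\bf Second part: telescoping.}
Fix a smooth even $\vartheta$ equal to $0$ on $[-\frac12,\frac12]$ and to $\pi/2$ outside $[-1,1]$. Define $\chi$ by $\wh\chi=\cos\vartheta$. Call a real $\psi$ \emph{annular} if it lies in a bounded set of Schwartz functions and has spectrum in $\frac18\leq|\xi|\leq2$. For such $\psi$ we show that
\begin{equation}\label{annular}
\sum_{i\in\mathcal I}\|\psi^i\|_*^2\leq CK^{-0.03}
\end{equation}
for every interval $\mathcal I\subset[0.4K,\infty)$ of at most $2K$ integers.

We may assume $|\wh\psi|\leq\frac12$. Define a real Schwartz function $\tilde\psi$ by prescribing the Fourier transform $\wh\chi(\xi/16)\sin\vartheta(16\xi)\,(1-|\wh\psi(\xi)|^2)^{1/2}$. The squared moduli of the transforms of $\psi$ and $\tilde\psi$ add up to $\wh\chi(\xi/16)^2-\wh\chi(16\xi)^2$. Therefore
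\[\mathsf K_i=\psi^i\otimes\psi^i+\tilde\psi^i\otimes\tilde\psi^i-\chi^{i-4}\otimes\chi^{i-4}+\chi^{i+4}\otimes\chi^{i+4}\]
satisfies $\widetilde{\mathsf K}_i(0,h)=0$ for all $h$. So the claim applies to these kernels, with consecutive $k_j$. Summing in $i$, dropping $\|\tilde\psi^i\|_*^2$ and using \eqref{single} for $\chi$, we obtain \eqref{annular}.

Next let $\delta_j=\chi^{i_{j-1}}-\chi^{i_j}$ and $\psi=\chi-\chi^2$, which is annular. Then
\[\|\delta_j\|_*^2=\|\chi^{i_{j-1}}\|_*^2-\|\chi^{i_j}\|_*^2-2\mathcal B(\chi^{i_j+2}\otimes\delta_j)-2\mathcal B(\psi^{i_j}\otimes\delta_j).\]
For $\mathsf K_j=\chi^{i_j+2}\otimes\delta_j$, the function $\widetilde{\mathsf K}_j$ vanishes unless $2^{-i_j-2}\leq\|\xi\|\leq2^{1-i_{j-1}}$, so the claim applies. The last term is at most $2\|\psi^{i_j}\|_*^2+\frac12\|\delta_j\|_*^2$. With \eqref{single} and \eqref{annular}, this proves the proposition for $\phi=\chi$.

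Finally, a smooth dyadic partition of the frequencies gives
\[\phi=\wh\phi(0)\chi+\sum_{l\geq-K/10}2^{-|l|}(\psi_{(l)})^l+\phi_{\rm high}.\]
Here the $\psi_{(l)}$ are annular, and each Schwartz seminorm of $\phi_{\rm high}$ is $O(2^{-K})$. Apply \eqref{annular} to each $\psi_{(l)}$, and the bound $\|A_{\kappa u}\|_2\leq\|\kappa\|_1\|u\|_\infty$ to $\phi_{\rm high}$.
\end{proof}

\subsection{The inverse theorem for unbounded functions}\label{Sec:Unbounded}
The averages weighted by $v$ are bounded in $L^2$, but not uniformly. A direct truncation would create an error larger than the correlation in Corollary \ref{KKL2}, so we need a stronger statement. We use the notation of Section \ref{Sec:KKL}.

\begin{prop}\label{L2}
Let $F,G$ be real and $1$-bounded, and let $f$ be supported on a square $B$ of side $L$. If $\|f\|_2\leq1$ and $\|f\|_\square\leq\sigma$, where $1/L\leq\sigma<1$, then
\[|\langle f,A_{\omega_L}\rangle|\leq C\exp(-\log^c(1/\sigma)).\]
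\end{prop}

\begin{proof}
For $h$ supported on $B$ put
\[\mathcal Th(y,z)=\sum_x\omega_L(x+y+z)F(x,z)h(x,y).\]
This is supported on a fixed rectangle with sides $O(L)$, and $\langle f,A_{\omega_L}\rangle=\langle\mathcal Tf,G\rangle$. We record two properties of $\mathcal T$; the same proofs give them for $\mathcal T^*$. By \eqref{Weyl}, the set where the Fourier transform of $\omega_L$ exceeds $\eta$ in modulus has measure at most $\eta^{-C}/L$.

First, this transform has $L^s$ norm $O(L^{-1/s})$ for some finite $s$. By the Hausdorff--Young inequality, convolution with $\omega_L$ is bounded from $L^2$ to $L^{2\kappa}$ for some $\kappa>1$, where $\Z$ carries $L^{-1}$ times counting measure. Interpolating with $L^\infty$, we get
\begin{equation}\label{improve}
\|\mathcal Th(y,\cdot)\|_{\kappa p}\leq C\|h(\cdot,y)\|_p\qquad\text{for all }p\geq2\text{ and all }y.
\end{equation}

Second, expand $\omega_L$ by Fourier inversion in $\langle\mathcal Th,a\otimes b\rangle$. The frequencies where the transform is at most $\eta$ contribute $O(\eta\|h\|_2)$, by Plancherel in $y$ and $z$ for fixed $x$. The others contribute $O(\eta^{-C}\|h\|_\square)$, as one sees by fixing $z$ and the frequency. Optimizing in $\eta$, for $0<t\leq1$,
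\begin{equation}\label{uniform}
\|h\|_2\leq1,\ \|h\|_\square\leq t\ \Longrightarrow\ \|\mathcal Th\|_\square\leq Ct^c.
\end{equation}

Suppose $|\langle f,A_{\omega_L}\rangle|\geq2\delta$ with $\delta$ small, and put $\Lambda=\log(1/\delta)$. We must show that $\log(1/\sigma)\leq\Lambda^C$, so we may assume $\log L\geq\Lambda^C$. The $y$ with $\|f(\cdot,y)\|_2>C/\delta$ contribute at most $\delta$, and deleting them does not increase $\|f\|_\square$. After rescaling, we may assume $\|f(\cdot,y)\|_2\leq1$ for all $y$, and $\|\mathcal Tf\|_2\geq\delta^3$.

Let $j=\lceil C_1\log\Lambda\rceil\leq\Lambda$, with $C_1$ to be chosen, and let $h=(\mathcal T^*\mathcal T)^jf$. The spectral theorem and H\"older's inequality give $\|\mathcal Th\|_2\geq\delta^{3(2j+1)}$. By \eqref{improve}, $\|h\|_p\leq C^j$ for $p=2\kappa^{2j}$. Truncating at height $2C^j$, we write $h=h'+h''$ with
\[|h'|\leq2C^j,\qquad\|h''\|_2\leq2C^j2^{-p/2}.\]
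Apply Corollary \ref{KKL2} to the normalized functions $h'$, $F$ and $\mathcal Th'$, with $\delta^{20j}$ in place of $\delta$. It gives $\|h'\|_\square\geq\exp(-\Lambda^{C_2})$, where $C_2$ does not depend on $C_1$. We choose $C_1$ so that $p\geq\Lambda^{C_2+3}$, which makes $h''$ negligible both in this application and in its conclusion. Applying \eqref{uniform} $2j$ times, we find
\[\tfrac12\exp(-\Lambda^{C_2})\leq\|h\|_\square\leq C^{2j}\sigma^{c^{2j}}.\]
Since $c^{-2j}\leq\Lambda^C$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{compare}}
Put $\mathbf u=\nu_W(1+v)$. For $L=2^k$ with $K\leq k\leq2K$, let $\kappa_L=\omega_L-\varphi_L\mathbf u$.

\begin{lem}\label{circle}
There are $c_1>0$ and numbers $\epsilon_r\geq0$ with $\sum_{r\bmod W}\epsilon_r\leq Ce^{-cJ}$ such that, for every interval $I$, every $r$ and every $\alpha$,
\[\Bigl|\sum_{m\in I,\ m\equiv r\ (W)}\kappa_L(m)e(\alpha m)\Bigr|\leq C\frac{|I|}L\epsilon_r+CL^{-c_1}.\]
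\end{lem}

\begin{proof}
Let $1_r$ be the indicator of the class of $r$, and put
\[\epsilon_r=\sup_{\theta\in\mathbb Q}\bigl|\E_n1_r(P(n))e(\theta P(n))-\E_m1_r(m)\mathbf u(m)e(\theta m)\bigr|.\]
The trigonometric polynomials $1_r$ and $1_r\mathbf u$ have $L^{o(1)}$ terms, with coefficients and denominators of size $L^{o(1)}$. Let $b=1/(10D)$.

Suppose $\alpha=\theta+t$, where $\theta$ has denominator at most $L^b$ and $|t|\leq L^{b-1}$. Split the sums over $n$ and over $m$ into residue classes, treating the terms of $1_r\mathbf u$ one at a time. Each of the two sums equals its mean in the definition of $\epsilon_r$ times $\int_I\varphi_L(s)e(ts)\,ds$, up to $O(L^{-b})$. For all other $\alpha$ both sums are $O(L^{-c})$, term by term, by \eqref{Weyl} and by summing geometric series.

It remains to bound $\sum_r\epsilon_r$. In the distribution of $P$ on $\prod_p\Z_p$, replace the factor at each $p\leq e^J$ by $\nu_{p^J}$. By \eqref{tail}, this changes it by $O(e^{-cJ})$ in total variation. For the new measure the two means agree, unless the denominator of $\theta$ contains a prime larger than $e^J$ or more than $J$ primes of $\mathcal P$. In that case the second mean vanishes. By Lemma \ref{local}(2), the first is then at most $W^{-1}\nu_W(r)\max(Ce^{-J/2},(Cw^{-1/2})^J)$.
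\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Take $c_0=\min(c_1/2,1/4)$, and let $k,k'\in[K,(1+c_0)K]$ and $L=2^k$. Put
\[R_k=A_{\omega_L}-A_{\varphi_L\nu_W},\qquad R_k'=A_{\varphi_L\nu_Wv},\qquad N_k=R_k-R_k'=A_{\kappa_L}.\]
Fix $x$ and $y$ modulo $W$, and split $x+y+z$ according to its residue $r$. Up to an error $O(W\|v\|_\infty/L)$, this writes $R_k'$ as a convex combination, with weights $\nu_W(r)/W$, of averages $A_{\varphi_{L/W}u}$ of rescaled arrays that do not depend on $k$. So Proposition \ref{square} gives, for all $k_0<\dots<k_n$ in our range,
\begin{equation}\label{Rprime}
\|R'_{k_0}\|_2^2+\sum_j\|R'_{k_j}-R'_{k_{j-1}}\|_2^2\leq CK^{-0.03}.
\end{equation}
In particular $\|N_k\|_2\leq C$.

Let $B$ be a square of side $\ell=2^K$, and let $B_{\xi,\eta}$ be its part with $(x,y)\equiv(\xi,\eta)$ modulo $W$. We claim that
\begin{equation}\label{small}
\sum_{\xi,\eta}\ \sup_{|a|,|b|\leq1}\Bigl|\sum_{(x,y)\in B_{\xi,\eta}}a(x)b(y)N_k(x,y)\Bigr|\leq Ce^{-cJ}\ell^2.
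\end{equation}
Fix $z$ in the definition of $N_k$. Then $x+y+z$ lies in an interval of length $2\ell$ and in the class $r=\xi+\eta+z$. By Plancherel and Lemma \ref{circle}, the sum over $B_{\xi,\eta}$ is at most $C(\ell/W)(\ell\epsilon_r/L+L^{-c_1})$. Summing over $\xi,\eta$ and over the $O(L)$ values of $z$ gives $C\ell^2(e^{-cJ}+WL^{1-c_1}/\ell)$, which proves \eqref{small}.

Separate the variables in $\varphi_{2^{k'}}(x+y+z)$ by Fourier inversion. On each $B_{\xi,\eta}$, this writes $A_{\varphi_{2^{k'}}\nu_W}$ as a superposition of $1$-bounded products $a(x)b(y)$, with total weight $O(1)$. By \eqref{small}, the mean of its product with $N_k$ is $O(e^{-cJ})$.

Also by \eqref{small}, the restriction of $N_k$ to any square of side $2^{k'}$ has $\|\cdot\|_\square\leq Ce^{-cJ}$ at that scale. Apply Proposition \ref{L2} on each square of a tiling, and average. Since $\|N_k\|_2\leq C$, the mean of $N_kA_{\omega_{2^{k'}}}$ is $O(\exp(-J^c))$. Altogether,
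\[|\E N_kR_{k'}|\leq K^{-10}.\]

It follows that $\|R_k\|_2^2\leq\|R'_k\|_2^2+2K^{-10}$ and
\[\|R_k-R_{k'}\|_2^2\leq\|R'_k-R'_{k'}\|_2^2+8K^{-10}.\]
So \eqref{Rprime} holds for $R$ as well. Each $R_k-R_K$ is a sum of increments over dyadic blocks of indices, with at most one block of each length. Hence $\|\max_k|R_k|\|_2\leq CK^{-0.015}\log K$, which is at most $K^{-0.01}$ for large $w$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}
Constant $P$ is trivial. Suppose first that $f_1,f_2$ take values in $[-1,1]$. Cover each range $[K_j,K_{j+1})$ by $O(\log K_j)$ ranges as in Theorem \ref{compare}, with $w=w_j$. The resulting bounds are summable, so by transference
\[A_{\omega_{2^k}}-A_{\varphi_{2^k}\nu^{(k)}}\longrightarrow0\qquad\mu\text{-a.e.}\]
By Theorem \ref{model}, $A_{\omega_{2^k}}$ converges $\mu$-a.e. Let $f_*$ be the $L^2$ limit of the averages in Theorem \ref{THM:1}, which exists by \cite{Walsh}. Partial summation identifies the limit of $A_{\omega_{2^k}}$ as $f_*\int\varphi$.

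For large $N$ write $P(N)=\lambda2^k$ with $1\leq\lambda<2$. The kernel
\[\varphi^{(\lambda)}(t)=D^{-1}\lambda^{-1/D}t^{1/D-1}1_{(0,\lambda]}(t),\]
taken at scale $2^k$, gives weight $(1+o(1))/N$ to each $n\in[\eta N,N]$, for any fixed $\eta>0$. Truncate and smooth $\varphi^{(\lambda)}$, and discretize $\lambda$. For each $\eta$ this yields finitely many nonnegative $\varphi\in C_c^\infty((0,\infty))$ with $|\int\varphi-1|\leq\eta$ such that, for every large $N$, the weights of one of them are within $\eta$ of $N^{-1}1_{[1,N]}$ in $\ell^1$. Hence, almost everywhere, all limit points of the averages lie within $2\eta$ of $f_*$. Letting $\eta\to0$ and using bilinearity proves the theorem for bounded functions.

In general we may assume $p_1,p_2<\infty$. Choose $1<r_i<p_i$ with $1/r_1+1/r_2=1$. By H\"older's inequality, the supremum over $N$ of the averages is at most
\[(M_S|f_1|^{r_1})^{1/r_1}(M_T|f_2|^{r_2})^{1/r_2},\]
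where $M_S$ and $M_T$ are the maximal averages along $P$. These are bounded on $L^p(\mu)$ for all $p>1$ by \cite{Bo1}, and approximation by bounded functions finishes the proof.\qed

\begin{proof}[Proof of Corollary \ref{COR}]
The density exists by Theorem \ref{THM:1} with $f_1=f_2=1_E$. Let $E'\subset E$ be the set where it vanishes. By dominated convergence, the averages over $n$ of $\mu(E'\cap S^{-P(n)}E'\cap T^{-P(n)}E')$ tend to $0$. The polynomial Szemer\'edi theorem \cite{BL1} forces $\mu(E')=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCL} K. Ball, E. Carlen, E. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994).
\bibitem{Be} V. Bergelson, \emph{Ergodic Ramsey theory---an update}, in Ergodic theory of $\Z^d$ actions, London Math. Soc. Lecture Note Ser. 228, 1996.
\bibitem{BL1} V. Bergelson, A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).
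\bibitem{BL2} V. Bergelson, A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).
\bibitem{Bom} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. 88 (1966).
\bibitem{Bo1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{Bo2} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).
\bibitem{DS1} S. Donoso, W. Sun, \emph{Pointwise multiple averages for systems with two commuting transformations}, arXiv:1509.09310.
\bibitem{DS2} S. Donoso, W. Sun, \emph{Pointwise convergence of some multiple ergodic averages}, arXiv:1609.02529.
\bibitem{DKST} P. Durcik, V. Kova\v c, K. A. \v Skreb, C. Thiele, \emph{Norm variation of ergodic averages with respect to two commuting transformations}, Ergodic Theory Dynam. Systems 39 (2019).
\bibitem{GY} P. Gopalan, A. Yehudayoff, \emph{Inequalities and tail bounds for elementary symmetric polynomials}, preprint, 2014.
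\bibitem{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{HKLMY} R. Han, V. Kova\v c, M. Lacey, J. Madrid, F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. 26 (2020).
\bibitem{HK} B. Host, B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).
\bibitem{HSY} W. Huang, S. Shao, X. Ye, \emph{Pointwise convergence of multiple ergodic averages and strictly ergodic models}, arXiv:1406.5930.
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.
\bibitem{Ko} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. 28 (2012).
\bibitem{KMT} B. Krause, M. Mirek, T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).
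\bibitem{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Corners with polynomial side length}, arXiv:2407.08637.
\bibitem{O1} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint, October 2026, \texttt{github.com/openai/math}.
\bibitem{O2} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint, October 2026, \texttt{github.com/openai/math}.
\bibitem{Tao} T. Tao, \emph{Norm convergence of multiple ergodic averages for commuting transformations}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Walsh} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).
\end{thebibliography}
\end{document}
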